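# Global stability of a uniform magnetic field for compressible non-resistive MHD in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small perturbations of a constant state with nonzero magnetic field generate global solutions of the viscous compressible MHD equations without magnetic diffusion in $\mathbb R^3$. The result covers both the barotropic and the heat-conducting system, with a general equation of state. No symmetry or admissibility condition is imposed on the data. The perturbation decays like $t^{-1/4}$ in $L^2$ and like $t^{-1/2}$ in $L^\infty$. For an open dense set of data these rates are exact, and $\int_0^t\|\nabla u\|_{L^\infty}\,ds$ grows like $\log t$.

## 1. Introduction

We study the Cauchy problem in $\mathbb R^3$ for

$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)+\nabla\big(P+\tfrac12|B|^2\big)=\operatorname{div}\mathbb S(\nabla u)+B\cdot\nabla B,\\
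&\rho c_V(\theta_t+u\cdot\nabla\theta)+\theta P_\theta\operatorname{div}u=k\Delta\theta+\mathbb S(\nabla u):\nabla u,\\
&B_t+u\cdot\nabla B-B\cdot\nabla u+B\operatorname{div}u=0,\qquad \operatorname{div}B=0.
\end{aligned}\tag{1.1}
$$

Here $\mathbb S(\nabla u)=\mu(\nabla u+\nabla u^T)+\lambda(\operatorname{div}u)I$, and $\mu,\lambda,k$ are constants. The functions $P(\rho,\theta)$ and $c_V(\rho,\theta)$ are smooth near $(1,1)$. We assume

$$\mu>0,\qquad 2\mu+\lambda>0,\qquad k>0,\qquad P_\rho(1,1)>0,\qquad c_V(1,1)>0.$$

After a rotation and a change of units, any constant state at rest with positive density, positive temperature and nonzero field becomes $(1,0,1,e_3)$. We write

$$W=(\rho-1,\ u,\ \theta-1,\ B-e_3).$$

When $P=P(\rho)$, the temperature is passive and $(\rho,u,B)$ solves the barotropic system. The barotropic problem is therefore a special case: take $c_V=k=1$ and $\theta_0=1$.

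### 1.1. Previous results

For *incompressible* non-resistive flow, global solutions near a uniform field were constructed by Lin–Xu–Zhang [10] and Xu–Zhang [20] under an admissibility condition on the initial field. Abidi–Zhang [1] removed that condition in three dimensions, and Deng–Zhang [4] studied the large-time behavior.

The following is known for *compressible* non-resistive flow.

* **Two space variables.** Global small solutions were obtained in $\mathbb R^2$ by Hu [6], Wu–Wu [16] and Zhu [21], and on $\mathbb T^2$ by Wu–Zhu [19] and Qiao–Sun–Wu–Xu [11]. Dong–Wu–Zhai [5] treated a $2\frac12$-dimensional model.
* **A three-dimensional slab.** Tan–Wang [14] treated the barotropic system and Li [9] the heat-conducting system, with the field transversal to the boundary.
* **The torus $\mathbb T^3$.** Wu–Zhai [18] treated Diophantine background fields; see [11] for non-isentropic extensions. Li–Li–Wu–Xu [8] treated the field $e_3$ for data with a reflection symmetry.
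* **The whole space $\mathbb R^3$.** Global solutions are known if horizontal magnetic diffusion is added [22].

The slab and torus results rely on a Poincaré-type inequality along the field, which fails in $\mathbb R^3$. Small-data global existence in $\mathbb R^3$ without magnetic diffusion is stated as an open problem in [17, 22, 23]. An early preprint [13] announces a barotropic $H^2$ result, but these later papers continue to list the problem as open, and we do not use that preprint.

### 1.2. New results

Let $\Sigma_n=\mathbb R^2\times(n,n+1)$. For $f\in H^3_{\rm loc}(\mathbb R^3)$ set

$$\|f\|_{\ell^1H^3}=\sum_{n\in\mathbb Z}\|f\|_{H^3(\Sigma_n)},\qquad \|f\|_{\ell^\infty H^3}=\sup_{n\in\mathbb Z}\|f\|_{H^3(\Sigma_n)}.$$

The space $\ell^1H^3$ is contained in $H^3$. It contains $W^{5,1}(\mathbb R^3)$, and it contains every $f$ with $\langle x_3\rangle^\sigma f\in H^3$ for some $\sigma>1/2$.

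**Theorem 1.** *There are $\varepsilon_0,C>0$ with the following property. If $\operatorname{div}B_0=0$ and $\varepsilon:=\|W_0\|_{\ell^1H^3}<\varepsilon_0$, then (1.1) has a unique global solution with*

$$W\in C([0,\infty);H^3),\qquad (u,\theta-1)\in L^2_{\rm loc}([0,\infty);H^4).$$

*For all $t\ge0$,*

$$(1+t)^{1/4}\|W(t)\|_{H^2}+(1+t)^{1/2}\|W(t)\|_{L^\infty}+(1+t)^{3/4}\|B\cdot\nabla W(t)\|_{H^1}\le C\varepsilon,\tag{1.2}$$

$$\int_0^t\|\nabla u\|_{L^\infty}\,ds\le C\varepsilon\log(2+t).\tag{1.3}$$

**Theorem 2.** *The set of data in Theorem 1 has a relatively open and dense subset, in the $\ell^1H^3$ topology, on which the following holds. There is $c>0$, depending on the data, such that for all large $t$,*

$$\|(\rho-1,B-e_3)(t)\|_{L^2}\ge ct^{-1/4},\qquad \|(\rho-1,B-e_3)(t)\|_{L^\infty}\ge ct^{-1/2},$$

$$\int_0^t\|\nabla u\|_{L^\infty}\,ds\ge c\log t.$$

Thus the bound $\nabla u\in L^1(0,\infty;L^\infty)$, the usual route to global existence for such systems, is generically false here. We make no claim about data that are small only in $H^3$.

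### 1.3. Method

We take two ideas from Deng–Zhang [4], which builds on [1, 10, 20]. The first is to choose Lagrangian labels in which the derivative along the magnetic field is exactly $\partial_3$. The second is to exploit the anisotropic decay of the resulting damped wave system, in which $\partial_3$ gains a factor $t^{-1/2}$. For compressible flow the field to straighten is $B/\rho$; compare [14]. We also use the total pressure as an unknown, as in [8, 11, 21].

In $\mathbb R^3$, the Lagrangian deformation gradient generically tends to the identity neither in time nor at spatial infinity. The nonlinear terms then decay no faster than the linear ones. Three steps deal with this, and they replace the Nash–Moser iteration of [4].

1. We measure the deformation on slabs of thickness $\sqrt{1+t}$. This gives a multiplier norm that stays small although $\nabla u\notin L^1_tL^\infty_x$.
2. We prove a linear estimate that loses neither derivatives nor powers of $t$ at the critical decay rate.
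3. We control the low frequencies of the pressure terms by the Piola identity and an elementary div–curl estimate, in the spirit of [3].

Throughout, $y=(y',y_3)$, $\xi=(\xi',\xi_3)$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. A hat denotes the Fourier transform in $y$, and a tilde the transform in $y'$ only. Until Section 7, implicit constants depend only on $\mu,\lambda,k,P,c_V$.

## 2. Field-line coordinates

We quote two standard facts. Fix a small $\eta>0$.

**(L) Local theory** [7, 15]. Suppose $W_0\in H^3$, $\|W_0\|_{L^\infty}\le\eta/2$ and $\operatorname{div}B_0=0$. Then the hyperbolic–parabolic system (1.1) has a unique solution with $W\in C([0,T];H^3)$, $(u,\theta-1)\in L^2(0,T;H^4)$ and $\|W\|_{L^\infty}<\eta$. The time $T>0$ depends only on an upper bound for $\|W_0\|_{H^3}$.

**(F) Flows** [2]. If $u\in L^1(0,T;H^3(\mathbb R^3))$, its flow $\Phi_t$ consists of $C^1$ diffeomorphisms with $\Phi_t-\mathrm{id}\in C([0,T];H^3)$. Moreover, $f(t)\circ\Phi_t\in C([0,T];H^3)$ whenever $f\in C([0,T];H^3)$.

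### 2.1. The initial labels

**Lemma 2.1.** *For small $\varepsilon$ there is a $C^1$ diffeomorphism $X_0=\mathrm{id}+Y_0$ of $\mathbb R^3$ with $\|Y_0\|_{\ell^\infty H^3}\lesssim\varepsilon$ and*

$$\partial_3X_0=(B_0/\rho_0)\circ X_0,\qquad (\rho_0\circ X_0)\det\nabla X_0=1.$$

*Composition with $X_0$ is bounded on $H^3$ and on $\ell^1H^3$, uniformly in the data.*

*Proof.* Let $g_0=B_0/\rho_0-e_3$. Since $H^3(\Sigma_n)$ is an algebra, $\|g_0\|_{\ell^1H^3}\lesssim\varepsilon$.

Let $\mathcal B$ be a fixed closed ball about $0$ in $\ell^\infty H^3$, so small that $|Y|,|\nabla Y|\le1/2$ for $Y\in\mathcal B$. Then $\mathrm{id}+Y$ is a bi-Lipschitz $C^1$ diffeomorphism, and

$$\|f\circ(\mathrm{id}+Y)\|_{H^3(\Sigma_n)}\lesssim\|f\|_{H^3(\mathbb R^2\times(n-1,n+2))}.\tag{2.1}$$

This follows from the chain rule. The terms $\nabla^2f\,\nabla^2Y$ are estimated in $L^4\times L^4$, and the terms $\nabla f\,\nabla^2Y$ and $\nabla f\,\nabla^3Y$ in $L^\infty\times L^2$.

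Define

$$\mathcal TY(y)=\int_{-\infty}^{y_3}\big(g_0\circ(\mathrm{id}+Y)\big)(y',z)\,dz.$$

By (2.1) and Minkowski's inequality,

$$\|\mathcal TY\|_{H^3(\Sigma_n)}\lesssim\sum_{j\le n+1}\|g_0\|_{H^3(\Sigma_j)}\lesssim\varepsilon.\tag{2.2}$$

For $Y,\bar Y\in\mathcal B$ we also have

$$\|\mathcal TY-\mathcal T\bar Y\|_{L^\infty}\lesssim\sum_j\|\nabla g_0\|_{L^\infty(\Sigma_j)}\|Y-\bar Y\|_{L^\infty}\lesssim\varepsilon\|Y-\bar Y\|_{L^\infty}.\tag{2.3}$$

By weak lower semicontinuity, $\mathcal B$ is complete in the $L^\infty$ metric. Hence $\mathcal T$ has a fixed point $Y_0$, and this gives the first identity.

Let $J_0=\det\nabla X_0$. Differentiating the first identity gives $\partial_3\nabla X_0=(\nabla g_0\circ X_0)\nabla X_0$. By Liouville's formula,

$$\partial_3\big((\rho_0\circ X_0)J_0\big)=J_0\,(\operatorname{div}B_0)\circ X_0=0.$$

By (2.2), $(\rho_0\circ X_0)J_0\to1$ as $y_3\to-\infty$. This gives the second identity. The last assertion follows from (2.1). ∎

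### 2.2. The equations

For a solution given by (L), set

$$X=\Phi_t\circ X_0,\qquad F_{ij}=\partial_jX_i,\qquad E=F-I,\qquad J=\det F,\qquad A=JF^{-T}.$$

The Piola identity says that each row of $A$ is divergence free.

The quantity $(\rho\circ X)J$ is constant in time. Both $\partial_3X$ and $(B/\rho)\circ X$ solve $\dot\zeta=(\nabla u\circ X)\zeta$. Lemma 2.1 therefore gives

$$\rho\circ X=J^{-1},\qquad B\circ X=J^{-1}\partial_3X.$$

Our unknown is $U=(q,h,v,\vartheta)\in\mathbb R^8$, where

$$h=\partial_3X-e_3,\qquad v=u\circ X,\qquad\vartheta=\theta\circ X-1,$$

$$q=Q(J,h):=P(J^{-1},1)+\frac{|e_3+h|^2}{2J^2}-P(1,1)-\frac12.$$

Put

$$\kappa=\frac1{1+P_\rho(1,1)}\in(0,1),\qquad K=\operatorname{diag}(1,1,1-\kappa),\qquad\beta=P_\theta(1,1),\qquad\gamma=c_V(1,1).$$

Then $Q_J(1,0)=-1/\kappa$ and $Q_h(1,0)=e_3$. For small $\eta$, the vectors $U$ and $W\circ X$ are therefore related by a smooth local diffeomorphism of $\mathbb R^8$ fixing $0$. By (F) and Lemma 2.1,

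$$U\in C([0,T];H^3),\qquad\|U(0)\|_{\ell^1H^3}\lesssim\varepsilon.$$

We write $O_j(U)$ for a smooth function of $U$ vanishing to order $j$ at $0$. Since $J-1=\kappa(h_3-q)+O_2(q,h)$, we have

$$b:=B\circ X-e_3=Kh+\kappa qe_3+O_2(q,h).\tag{2.4}$$

The perturbation of the total pressure is $\pi=q+\beta\vartheta+O_2(U)$. System (1.1) gives

$$
\begin{aligned}
&q_t=Q_J\,A:\nabla v+Q_h\cdot\partial_3v,\qquad h_t=\partial_3v,\\
&v_t+A\nabla\pi-\partial_3b=\operatorname{div}\big(\mathbb S(\nabla vF^{-1})A\big),\\
&c_V\vartheta_t+\theta P_\theta\,A:\nabla v=k\operatorname{div}(J^{-1}A^TA\nabla\vartheta)+J\,\mathbb S(\nabla vF^{-1}):(\nabla vF^{-1}).
\end{aligned}
$$

Divide the last equation by $c_V$ and separate the linear terms:

$$
\begin{aligned}
&q_t+\kappa^{-1}\operatorname{div}(Kv)=N_q,\\
&h_t-\partial_3v=0,\\
&v_t-\operatorname{div}\mathbb S(\nabla v)+K(\nabla q-\partial_3h)+\beta\nabla\vartheta=N_v,\\
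&\vartheta_t+\gamma^{-1}(\beta\operatorname{div}v-k\Delta\vartheta)=N_\vartheta.
\end{aligned}\tag{2.5}
$$

Let $\mathfrak f$ denote any tensor-valued function of $(E,U)$ that is smooth near $0$. Let $\mathfrak e$ denote one that also vanishes at $0$. Suppressing contractions, we have

$$
\begin{aligned}
N_q={}&-\kappa^{-1}(A-I):\nabla v+O_1(U)\,\mathfrak f\nabla v,\\
N_v={}&-(A-I)\nabla(q+\beta\vartheta)+\operatorname{div}\big(\mathfrak e\nabla v+\mathfrak f\,O_2(U)\big),\\
N_\vartheta={}&-\gamma^{-1}\beta(A-I):\nabla v+\operatorname{div}(\mathfrak e\nabla\vartheta)\\
&+O_1(U)\,\mathfrak f\nabla v+O_1(U)\operatorname{div}(\mathfrak f\nabla\vartheta)+\mathfrak f\,\nabla v\,\nabla v.
\end{aligned}\tag{2.6}
$$

In $N_v$ we used the Piola identity to write $A\nabla O_2(U)=\operatorname{div}(A\,O_2(U))$.

Finally, $\operatorname{div}B=0$ becomes $\operatorname{div}(A^Tb)=0$. Both $q$ and $h$ are smooth functions of $E$ vanishing at $0$. So (2.4) gives

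$$\operatorname{div}(Kh+\kappa qe_3)=\operatorname{div}R,\qquad R:=Kh+\kappa qe_3-A^Tb=\mathfrak r(E)\binom qh,\tag{2.7}$$

where $\mathfrak r$ is a smooth matrix function with $\mathfrak r(0)=0$.

## 3. Product estimates

Let $r\ge1$. An *$r$-slab* is a set $\Omega=\mathbb R^2\times(z_0,z_0+r)$. For $m=1,2$ define

$$\|f\|_{\mathcal H^m(\Omega)}^2=\|f\|_{H^m(\Omega)}^2+r^2\|\partial_3f\|_{H^{m-1}(\Omega)}^2.$$

We write $\mathcal H^m$ for the same norm on $\mathbb R^3$. We also set

$$\|f\|_{\mathcal M}=\sup_{r\text{-slabs }\Omega}r^{-1/2}\|f\|_{\mathcal H^2(\Omega)},\qquad\|f\|_*=\|f\|_{\dot H^{-1}}+r\|\partial_3f\|_{\dot H^{-1}},$$

and $\|f\|_{\infty,2}=\operatorname{ess\,sup}_z\|f(\cdot,z)\|_{L^2(\mathbb R^2)}$. All constants in this section are independent of $r$.

**Lemma 3.1.**

*(a)* $\|f\|_{L^\infty}+\|f\|_{\infty,2}+\|\nabla f\|_{\infty,2}\lesssim\|f\|_{\mathcal M}\le r^{-1/2}\|f\|_{\mathcal H^2}$.

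*(b)* $\|fg\|_{\mathcal H^m}\lesssim\|f\|_{\mathcal M}\|g\|_{\mathcal H^m}$ *for $m=1,2$.*

*(c) If $\Theta$ is smooth near $0$, $\Theta(0)=0$ and $\|f\|_{\mathcal M}$ is small, then* $\|\Theta(f)\|_{\mathcal M}\lesssim\|f\|_{\mathcal M}$ *and* $\|\Theta(f)\|_{\mathcal H^2}\lesssim\|f\|_{\mathcal H^2}$.

*Proof.* Fix an $r$-slab $\Omega$. For $z\in(z_0,z_0+r)$,

$$|\tilde f(\xi',z)|^2\le\frac1r\int_{z_0}^{z_0+r}|\tilde f|^2\,dy_3+2\int_{z_0}^{z_0+r}|\tilde f|\,|\partial_3\tilde f|\,dy_3.$$

Multiply by $\langle\xi'\rangle^{2m-1}$, integrate in $\xi'$ and use Cauchy–Schwarz. This gives

$$\sup_z\|f(\cdot,z)\|_{H^{m-1/2}(\mathbb R^2)}\lesssim r^{-1/2}\|f\|_{\mathcal H^m(\Omega)}.\tag{3.1}$$

Now $H^{3/2}(\mathbb R^2)\subset L^\infty$, and

$$\|f\|_{\mathcal H^2(\Omega)}\simeq\|f\|_{\mathcal H^1(\Omega)}+\|\nabla f\|_{\mathcal H^1(\Omega)}.$$

Part (a) follows. Since $H^{1/2}(\mathbb R^2)\subset L^4$, (3.1) also gives

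$$\|fg\|_{L^2(\Omega)}\lesssim r^{-1/2}\|f\|_{\mathcal H^1(\Omega)}\|g\|_{H^1(\Omega)}.\tag{3.2}$$

Let $Z\in\{\partial_1,\partial_2,r\partial_3\}$, so that $\|Zf\|_{H^1(\Omega)}\lesssim\|f\|_{\mathcal H^2(\Omega)}$. Estimate $fg$ and $fZg$ in $L^2(\Omega)$ by placing $f$ in $L^\infty$, and estimate $gZf$ by (3.2). We obtain

$$\|fg\|_{\mathcal H^1(\Omega)}\lesssim r^{-1/2}\|f\|_{\mathcal H^2(\Omega)}\|g\|_{\mathcal H^1(\Omega)}.$$

Applying this to $fg$, $f\nabla g$ and $g\nabla f$ gives

$$\|fg\|_{\mathcal H^2(\Omega)}\lesssim r^{-1/2}\|f\|_{\mathcal H^2(\Omega)}\|g\|_{\mathcal H^2(\Omega)}.$$

Squaring and summing over a partition of $\mathbb R^3$ into $r$-slabs proves (b).

For (c), write $\partial_iZ\Theta(f)=\Theta'(f)\partial_iZf+\Theta''(f)\partial_if\,Zf$ and apply (3.2) to the last term. The lower-order derivatives are immediate, so

$$\|\Theta(f)\|_{\mathcal H^2(\Omega)}\lesssim(1+\|f\|_{\mathcal M})\|f\|_{\mathcal H^2(\Omega)}.$$

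Taking the supremum over slabs, or summing squares, proves (c). ∎

**Lemma 3.2.**

*(a)* $\|\operatorname{div}f\|_*+\|\operatorname{div}f\|_{\mathcal H^1}\lesssim\|f\|_{\mathcal H^2}$.

*(b)* $\|fg\|_*\lesssim r^{1/2}\|f\|_{\mathcal H^1}\|g\|_{\mathcal H^1}$.

*(c) If $\operatorname{div}a=0$ and $f\in H^1$, then* $\|a\cdot\nabla f\|_{\dot H^{-1}}\lesssim\|a\|_{\infty,2}\|\nabla f\|_{L^2}$.

*Proof.* Part (a) is immediate. For (b), Sobolev's inequality gives

$$\|fg\|_{\dot H^{-1}}\lesssim\|fg\|_{L^{6/5}}\le\|f\|_{L^3}\|g\|_{L^2}.$$

Also $r\|\partial_3(fg)\|_{\dot H^{-1}}\le r\|fg\|_{L^2}$, which we bound by summing the squares of (3.2) over slabs.

For (c), by density and duality it suffices to bound $\int(a\cdot\nabla f)\phi$ when $\hat f,\hat\phi\in C_c^\infty(\mathbb R^3\setminus\{0\})$. Let $f_j,\phi_l$ be the homogeneous Littlewood–Paley pieces.

For $j\le l$, Bernstein's inequality in $\mathbb R^2$ gives

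$$\|\nabla f_j(\cdot,z)\|_{L^\infty(\mathbb R^2)}\lesssim2^j\|\nabla f_j(\cdot,z)\|_{L^2(\mathbb R^2)}.$$

Hölder's inequality on each horizontal plane, followed by Cauchy–Schwarz in $z$, then gives

$$\Big|\int(a\cdot\nabla f_j)\phi_l\Big|\lesssim2^{j-l}\|a\|_{\infty,2}\|\nabla f_j\|_{L^2}\|\nabla\phi_l\|_{L^2}.$$

For $j>l$, the identity $\int(a\cdot\nabla f_j)\phi_l=-\int(a\cdot\nabla\phi_l)f_j$ gives the same bound with the factor $2^{l-j}$. Summing in $j$ and $l$ by Schur's test yields $C\|a\|_{\infty,2}\|\nabla f\|_{L^2}\|\nabla\phi\|_{L^2}$. ∎

**From now on, the norms at time $t$ are taken with**

$$\tau=1+t,\qquad r=\tau^{1/2}.$$

For a function $g\ge0$ on $[0,T]$, set

$$[g]_T=\sup_{t\le T}\ \tau^{-7/4}\Big(\int_0^t(1+s)^4g(s)^2\,ds\Big)^{1/2}.$$

This norm expresses decay like $\tau^{-3/4}$ in the mean-square sense. In particular, $[\tau^{-3/4}]_T\lesssim1$. The integral of $g$ over $\{s\le T:2^j\le1+s\le2^{j+1}\}$ is $\lesssim2^{j/4}[g]_T$. Consequently, for $t\le T$,

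$$
\begin{gathered}
\Big(\int_{t/2}^tg^2\,ds\Big)^{1/2}\lesssim\tau^{-1/4}[g]_T,\qquad\int_0^tg\,ds\lesssim\tau^{1/4}[g]_T,\\
\int_0^t(1+s)^{-1/4}g\,ds\lesssim[g]_T\log(2+t).
\end{gathered}\tag{3.3}
$$

## 4. The linear estimate

### 4.1. Analysis at a fixed frequency

Fix $\xi\ne0$. Equip $\mathbb C^8$ with the inner product

$$(U\,|\,U_1)=\kappa q\bar q_1+Kh\cdot\bar h_1+v\cdot\bar v_1+\gamma\vartheta\bar\vartheta_1$$

and its norm $|\cdot|$. In Fourier variables, the homogeneous form of (2.5) is $U_t=\mathcal L(\xi)U$. With $w=\xi q-\xi_3h$,

$$
\mathcal L(\xi)U=\begin{pmatrix}
-i\kappa^{-1}\xi\cdot Kv\\
i\xi_3v\\
-\mu|\xi|^2v-(\mu+\lambda)\xi(\xi\cdot v)-iKw-i\beta\xi\vartheta\\
-\gamma^{-1}(i\beta\,\xi\cdot v+k|\xi|^2\vartheta)
\end{pmatrix}.
$$

The first-order part is skew-adjoint, and the second-order part is self-adjoint. Hence

$$\mathcal L(\xi)^*=\mathcal L(-\xi),\qquad\operatorname{Re}(\mathcal LU\,|\,U)\le-c|\xi|^2(|v|^2+|\vartheta|^2).\tag{4.1}$$

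The vector $\nu=(\xi_3,\xi,0,0)$ lies in the kernels of both $\mathcal L$ and $\mathcal L^*$. Let $\Pi$ be the orthogonal projection onto $\nu^\perp$. It commutes with $\mathcal L$, and it leaves $v$, $\vartheta$ and $w$ unchanged. Define

$$\omega=\frac{|\xi_3|}{\langle\xi\rangle},\qquad MU=\Big(\frac{|\xi|}{\langle\xi\rangle}q,\ \omega h,\ |\xi|v,\ |\xi|\vartheta\Big).$$

Both $M$ and $\Pi$ are self-adjoint and even in $\xi$. Moreover $|MU|\ge\omega|U|$.

**Lemma 4.1.** *The following hold uniformly in $\xi\neq0$.*

*(a) There is a Hermitian form $\mathcal E(V)\simeq|V|^2$ such that every solution $V(t)\in\nu^\perp$ of $V_t=\mathcal LV+\Pi MG$ satisfies*

$$\frac d{dt}\mathcal E(V)+c|MV|^2\le C|G|^2.\tag{4.2}$$

*(b) The matrices $S(t)=e^{t\mathcal L}\Pi$ satisfy*

$$\|S(t)\|\le1,\qquad\int_0^\infty\|S(t)M\|^2\,dt\lesssim1,\qquad\|S(t)M\|\lesssim t^{-1/2}.$$

*Proof.* (a) Write $V=(q,h,v,\vartheta)$. The condition $V\in\nu^\perp$ reads $\xi\cdot Kh=-\kappa\xi_3q$. Expanding $Kw\cdot\bar w$ and using this relation in the cross term, we find

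$$Kw\cdot\bar w=(K\xi\cdot\xi+2\kappa\xi_3^2)|q|^2+\xi_3^2\,Kh\cdot\bar h.$$

It follows that

$$|MV|^2\simeq\langle\xi\rangle^{-2}|w|^2+|\xi|^2(|v|^2+|\vartheta|^2).\tag{4.3}$$

Since $(\Pi MG\,|\,V)=(G\,|\,MV)$, (4.1) gives

$$\frac d{dt}|V|^2+c|\xi|^2(|v|^2+|\vartheta|^2)\le2|G|\,|MV|.$$

We add a compensating term of Kawashima type [7],

$$\mathcal C=\langle\xi\rangle^{-2}\operatorname{Re}(v\cdot\overline{iw}),\qquad|\mathcal C|\lesssim|V|^2.$$

Because $\Pi$ preserves $v$ and $w$, the equation gives

$$|v_t+iKw|\lesssim|\xi|^2|v|+|\xi||\vartheta|+|\xi||G|,\qquad|w_t|\lesssim|\xi|^2|v|+|\xi||G|.$$

By Young's inequality,

$$\frac d{dt}\mathcal C+c\langle\xi\rangle^{-2}|w|^2\lesssim|\xi|^2(|v|^2+|\vartheta|^2)+|G|^2.$$

Take $\mathcal E=|V|^2+c_1\mathcal C$ with $c_1>0$ small. Then (4.3) and Young's inequality give (4.2).

(b) By (4.1), $e^{t\mathcal L}$ is a contraction. Apply (a) at the frequency $-\xi$ with $G=0$. This gives

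$$\int_0^\infty|MS(t)^*e|^2\,dt\lesssim|e|^2\qquad\text{for every }e\in\mathbb C^8.$$

Summing over an orthonormal basis and taking adjoints gives the integral bound. Since $S(t+s)M=e^{s\mathcal L}S(t)M$, the function $\|S(t)M\|$ is nonincreasing. The pointwise bound follows. ∎

### 4.2. Decay

We use $\Pi$ and $M$ also for the corresponding Fourier multipliers. By Plancherel's theorem,

$$\|f\|_{\mathcal H^m}^2\simeq\int\langle\xi\rangle^{2m}(1+\tau\omega^2)|\hat f|^2\,d\xi.\tag{4.4}$$

**Proposition 4.2.** *Let $U\in C([0,T];H^3)$ solve $\hat U_t=\mathcal L\hat U+M\hat G$, and let $V=\Pi U$. Then, uniformly in $T$,*

$$\sup_{t\le T}\tau^{1/4}\|V\|_{\mathcal H^2}+\big[\|MV\|_{\mathcal H^2}\big]_T\lesssim\Lambda:=\|U(0)\|_{\ell^1H^3}+\big[\|G\|_{\mathcal H^2}\big]_T.$$

*Proof.* We use an anisotropic form of Schonbek's Fourier splitting [12]. Multiply (4.2) by $\varphi=\tau^4(1+\tau\omega^2)$.

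We have $\varphi_t\le5\varphi/\tau$ and $|M\hat V|\ge\omega|\hat V|$. So for a large fixed constant $C_1$, the term $\varphi_t\mathcal E$ is absorbed by the dissipation outside the set

$$\Xi_t=\{\xi:\tau\omega^2\le C_1\}.$$

On $\Xi_t$ we have $\varphi_t\lesssim\tau^3$. Therefore

$$\frac d{dt}\big(\varphi\,\mathcal E(\hat V)\big)+c\varphi|M\hat V|^2\lesssim\varphi|\hat G|^2+\tau^3\mathbf 1_{\Xi_t}|\hat V|^2.\tag{4.5}$$

We claim that

$$\int_{\Xi_t}\langle\xi\rangle^4|\hat V(t)|^2\,d\xi\lesssim\Lambda^2\tau^{-1/2}.\tag{4.6}$$

Duhamel's formula and Lemma 4.1(b) give

$$|\hat V(t)|\lesssim|\hat U(0)|+t^{-1/2}\int_0^{t/2}|\hat G|\,ds+\Big(\int_{t/2}^t|\hat G|^2\,ds\Big)^{1/2}.$$

The last two terms have norm $\lesssim\Lambda\tau^{-1/4}$ in $L^2(\langle\xi\rangle^4d\xi)$. For $t\ge1$ this follows from Minkowski's inequality and (3.3). For $t\le1$ it follows from Cauchy–Schwarz.

For the first term, the required bound is trivial if $\tau\le4C_1$. If $\tau>4C_1$, then on $\Xi_t$ we have $\langle\xi\rangle\simeq\langle\xi'\rangle$ and $|\xi_3|\lesssim\tau^{-1/2}\langle\xi'\rangle$. Hence

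$$
\begin{aligned}
\int_{\Xi_t}\langle\xi\rangle^4|\hat U(0)|^2\,d\xi
&\lesssim\tau^{-1/2}\int\langle\xi'\rangle^5\Big(\int|\tilde U(0,\xi',z)|\,dz\Big)^2d\xi'\\
&\lesssim\tau^{-1/2}\Big(\int\|U(0,\cdot,z)\|_{H^{5/2}(\mathbb R^2)}\,dz\Big)^2\lesssim\Lambda^2\tau^{-1/2}.
\end{aligned}
$$

This proves (4.6).

Now integrate (4.5) in time and against $\langle\xi\rangle^4d\xi$. By (4.4) and (4.6),

$$\tau^4\|V(t)\|_{\mathcal H^2}^2+\int_0^t(1+s)^4\|MV(s)\|_{\mathcal H^2}^2\,ds\lesssim\Lambda^2\tau^{7/2}.$$

This is the assertion. ∎

## 5. The nonlinear estimate

Consider a solution on $[0,T]$ in the class of (L). Define

$$\mathcal D(t)=\|MU\|_{\mathcal H^2}\simeq\|(\nabla q,\partial_3h)\|_{\mathcal H^1}+\|(\nabla v,\nabla\vartheta)\|_{\mathcal H^2},$$

$$\Gamma(T)=\sup_{t\le T}\tau^{1/4}\|U\|_{\mathcal H^2}+[\mathcal D]_T.$$

Since $U\in C([0,T];H^3)$, the function $\Gamma$ is finite and continuous. Also $\Gamma(0)\lesssim\varepsilon$.

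**Proposition 5.1.** *There are $\delta_0,C_0>0$, independent of $T$, such that $\delta:=\varepsilon+\Gamma(T)\le\delta_0$ implies*

$$\Gamma(T)\le C_0(\varepsilon+\delta^2).$$

*Proof.* By the definition of $\Gamma$ and Lemma 3.1(a),

$$\|U\|_{\mathcal H^2}\le\delta r^{-1/2},\qquad\|U\|_{\mathcal M}\le\delta r^{-1},\qquad\|U\|_{\mathcal M}\|U\|_{\mathcal H^2}\le\delta^2\tau^{-3/4}.\tag{5.1}$$

**Step 1: the deformation stays small.** We have

$$E(t)=\nabla Y_0+\int_0^t\nabla v\,ds,\qquad\partial_3E=\nabla h.$$

An $r$-slab $\Omega$ meets at most $r+2$ of the slabs $\Sigma_n$. By Lemma 2.1 and (3.3),

$$\|E(t)\|_{H^2(\Omega)}\lesssim\varepsilon r^{1/2}+\int_0^t\mathcal D\,ds\lesssim\delta r^{1/2}.$$

By (5.1),

$$r\|\partial_3E\|_{H^1(\Omega)}\lesssim r\|h\|_{H^2}\lesssim\delta r^{1/2}.$$

Hence

$$\|E(t)\|_{\mathcal M}\lesssim\delta.\tag{5.2}$$

In particular $\|E\|_{L^\infty}\lesssim\delta$. For small $\delta_0$, Lemma 3.1 now gives

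$$\|\mathfrak e\,g\|_{\mathcal H^m}\lesssim\delta\|g\|_{\mathcal H^m},\qquad\|\mathfrak f\,g\|_{\mathcal H^m}\lesssim\|g\|_{\mathcal H^m},\qquad m=1,2.\tag{5.3}$$

Since $|\partial_3A|\lesssim|\nabla h|$, Lemma 3.1(a) also gives

$$\|A-I\|_{\infty,2}+r\|\partial_3A\|_{\infty,2}\lesssim\|E\|_{\mathcal M}+r\|h\|_{\mathcal M}\lesssim\delta.\tag{5.4}$$

**Step 2: the forcing.** System (2.5) has the form required in Proposition 4.2, with

$$\hat G=|\xi|^{-1}\big(\langle\xi\rangle\hat N_q,\ 0,\ \hat N_v,\ \hat N_\vartheta\big).$$

Splitting (4.4) into $|\xi|\le1$ and $|\xi|>1$ gives

$$\|G\|_{\mathcal H^2}\lesssim\|(N_q,N_v,N_\vartheta)\|_*+\|N_q\|_{\mathcal H^2}+\|(N_v,N_\vartheta)\|_{\mathcal H^1}.\tag{5.5}$$

Every term in (2.6) is of one of four types.

*(i) Terms $a\cdot\nabla f$, where $a$ is a row of $A-I$ and $f$ is a component of $(q,v,\vartheta)$.* By (5.3), the $\mathcal H^1$ norm is $\lesssim\delta\mathcal D$. In $N_q$ only components of $v$ occur, so there the $\mathcal H^2$ norm is also $\lesssim\delta\mathcal D$.

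Both $a$ and $\partial_3a$ are divergence free. Lemma 3.2(c) and (5.4) therefore give

$$\|a\cdot\nabla f\|_*\lesssim\big(\|a\|_{\infty,2}+r\|\partial_3a\|_{\infty,2}\big)\|\nabla f\|_{L^2}+\|a\|_{\infty,2}\,r\|\partial_3\nabla f\|_{L^2}\lesssim\delta\mathcal D.$$

*(ii) Divergences of $\mathfrak e\nabla v$, $\mathfrak e\nabla\vartheta$ and $\mathfrak f\,O_2(U)$.* These do not occur in $N_q$. By (5.1), (5.3) and Lemma 3.1, the three tensors have $\mathcal H^2$ norm $\lesssim\delta\mathcal D+\delta^2\tau^{-3/4}$. Lemma 3.2(a) bounds their contribution to (5.5) by the same quantity.

*(iii) Terms $O_1(U)g$, with $g=\mathfrak f\nabla v$ or $g=\operatorname{div}(\mathfrak f\nabla\vartheta)$.* In both cases $\|g\|_{\mathcal H^1}\lesssim\mathcal D$. Only the first case occurs in $N_q$, and in that case $\|g\|_{\mathcal H^2}\lesssim\mathcal D$. By (5.3), the required $\mathcal H^m$ norms are $\lesssim\delta\mathcal D$. Lemma 3.2(b) gives

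$$\|O_1(U)g\|_*\lesssim r^{1/2}\|U\|_{\mathcal H^2}\,\mathcal D\lesssim\delta\mathcal D.$$

*(iv) The term $\mathfrak f\,\nabla v\,\nabla v$ in $N_\vartheta$.* We have $\|\mathfrak f\nabla v\|_{\mathcal H^2}\lesssim\mathcal D$ and $\|\nabla v\|_{\mathcal H^1}\lesssim\delta r^{-1/2}$. Lemmas 3.1(a), 3.1(b) and 3.2(b) give

$$\|\mathfrak f\,\nabla v\,\nabla v\|_{\mathcal H^1}+\|\mathfrak f\,\nabla v\,\nabla v\|_*\lesssim\delta\mathcal D.$$

Altogether, $\|G\|_{\mathcal H^2}\lesssim\delta\mathcal D+\delta^2\tau^{-3/4}$, so $[\|G\|_{\mathcal H^2}]_T\lesssim\delta^2$. Proposition 4.2 yields

$$\sup_{t\le T}\tau^{1/4}\|\Pi U\|_{\mathcal H^2}+\big[\|M\Pi U\|_{\mathcal H^2}\big]_T\lesssim\varepsilon+\delta^2.\tag{5.6}$$

**Step 3: the undamped mode.** Let $U^0=U-\Pi U$. The constraint (2.7) says that $(\hat U\,|\,\nu)=\xi\cdot\hat R$. Thus

$$\hat U^0=\frac{\xi\cdot\hat R}{|\nu|^2}\,\nu.$$

Since $|\nu|\simeq|\xi|$ and $|M\nu|\lesssim\omega|\xi|$, we have $|\hat U^0|\lesssim|\hat R|$ and $|M\hat U^0|\lesssim\omega|\hat R|$. Therefore

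$$\|U^0\|_{\mathcal H^2}\lesssim\|R\|_{\mathcal H^2},\qquad\|MU^0\|_{\mathcal H^2}\lesssim\|\partial_3R\|_{\mathcal H^1}.$$

By (5.1) and (5.3), $\|R\|_{\mathcal H^2}\lesssim\delta^2\tau^{-1/4}$. Moreover,

$$\partial_3R=\mathfrak r(E)\,\partial_3\binom qh+\big(\mathfrak r'(E)\nabla h\big)\binom qh,$$

so

$$\|\partial_3R\|_{\mathcal H^1}\lesssim\delta\mathcal D+\|U\|_{\mathcal M}\|\nabla h\|_{\mathcal H^1}\lesssim\delta\mathcal D+\delta^2\tau^{-3/4}.$$

Thus $U^0$ contributes at most $C\delta^2$ to $\Gamma(T)$. Together with (5.6), this proves the proposition. ∎

## 6. Proof of Theorem 1

Let $[0,T^*)$ be the maximal interval on which the solution exists in the class of (L). For small $\varepsilon_0$, Proposition 5.1 and the continuity of $\Gamma$ give

$$\Gamma(T)\lesssim\varepsilon\qquad\text{for all }T<T^*.$$

**Eulerian estimates.** By (5.2), $J\simeq1$, and both $F$ and $F^{-1}$ are uniformly bounded. Since $(\nabla f)\circ X=F^{-T}\nabla(f\circ X)$, (5.3) gives

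$$\|f\|_{H^1}\lesssim\|f\circ X\|_{H^1},\qquad\|f\|_{H^2}\lesssim\|f\circ X\|_{\mathcal H^2}.$$

We have $W\circ X=O_1(U)$ and $(\rho^{-1}B\cdot\nabla W)\circ X=\partial_3(W\circ X)$. So (5.1) and Lemma 3.1 give (1.2) on $[0,T^*)$. For the last term in (1.2), we also use that multiplication by $\rho\in1+H^2$ is bounded on $H^1$.

Similarly, $(\nabla u)\circ X=\nabla v\,F^{-1}$ gives

$$\|\nabla u\|_{H^2}\lesssim\mathcal D,\qquad\|\nabla u\|_{L^\infty}\lesssim\tau^{-1/4}\mathcal D.\tag{6.1}$$

Estimate (1.3) follows from (6.1) and (3.3).

**Continuation.** Write $W^1=(\rho-1,B-e_3)$ and $W^2=(u,\theta-1)$. For suitable smooth functions $g_i$, system (1.1) has the form

$$W^1_t+u\cdot\nabla W^1=g_1(W)\nabla u,$$

$$W^2_t-\mathcal PW^2=f:=O_1(W)\nabla^2W^2+g_2(W)\nabla W+g_3(W)\nabla u\,\nabla u.$$

Here $\mathcal PW^2=(\operatorname{div}\mathbb S(\nabla u),\gamma^{-1}k\Delta\theta)$ is strongly elliptic with constant coefficients. The standard transport and parabolic energy estimates, justified by mollification, give

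$$\frac d{dt}\|W^1\|_{H^3}^2\lesssim\|\nabla u\|_{H^2}\|W\|_{H^3}^2+\|\nabla u\|_{H^3}\|W\|_{H^3},$$

$$\frac d{dt}\|W^2\|_{H^3}^2+c\|\nabla W^2\|_{H^3}^2\lesssim\|f\|_{H^2}^2+\|W\|_{H^3}^2.$$

Since $H^2$ is an algebra and $\|W\|_{H^2}\lesssim\varepsilon$,

$$\|f\|_{H^2}\lesssim\varepsilon\|\nabla W^2\|_{H^3}+(1+\|\nabla u\|_{H^2})\|W\|_{H^3}.$$

Adding the two energy estimates and using (6.1), we obtain

$$\frac d{dt}\|W\|_{H^3}^2+c\|\nabla W^2\|_{H^3}^2\lesssim(1+\mathcal D^2)\|W\|_{H^3}^2.$$

Suppose $T^*<\infty$. Then $\mathcal D\in L^2(0,T^*)$, so Gronwall's inequality bounds $\|W\|_{H^3}$ on $[0,T^*)$. Also $\|W\|_{L^\infty}\le C\varepsilon\le\eta/2$. By (L), the solution extends past $T^*$, which is a contradiction. Hence $T^*=\infty$. Uniqueness follows from (L). ∎

## 7. Proof of Theorem 2

Define the total displacement along the initial field lines by

$$Y_\infty(y')=\lim_{z\to+\infty}Y_0(y',z)=\int_{\mathbb R}h(0,y',z)\,dz.$$

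The integral converges in $H^3(\mathbb R^2)$, and $Y_0(\cdot,z)\to0$ in $H^3(\mathbb R^2)$ as $z\to-\infty$. The condition $Y_\infty\equiv0$ is the analogue of the admissibility condition of [10, 20]. We show that the data with $Y_\infty\not\equiv0$ have all the properties in Theorem 2.

**Openness.** By the contraction estimate (2.3), two sets of data satisfy

$$\|Y_0-\bar Y_0\|_{L^\infty}\lesssim\|g_0-\bar g_0\|_{\ell^1H^3}.$$

So $Y_\infty\in L^\infty$ depends continuously on the data.

**Density.** The curve $z\mapsto X_0(y',z)$ is the graph $x'=\zeta(x_3)$ of a solution of

$$\frac{d\zeta}{dx_3}=\frac{(B_{0,1},B_{0,2})}{B_{0,3}}(\zeta,x_3),\qquad\zeta(-\infty)=y'.$$

The Lipschitz constant in $\zeta$ of the right-hand side is integrable in $x_3$. So this solution is unique, and it does not depend on $\rho_0$.

Along the curve, $dy_3=(\rho_0/B_{0,3})\,dx_3$. Hence

$$Y_{\infty,3}(y')=\int_{\mathbb R}\Big(1-\frac{\rho_0}{B_{0,3}}\Big)(\zeta(x_3),x_3)\,dx_3.$$

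These curves fill $\mathbb R^3$. If $Y_\infty\equiv0$, add to $\rho_0$ an arbitrarily small nonzero, nonnegative function in $C_c^\infty$. This makes $Y_{\infty,3}$ negative somewhere.

**Lower bounds.** Constants may now depend on the data. Assume $Y_\infty\not\equiv0$. Since $Y_\infty\in L^2(\mathbb R^2)$, its gradient is not zero. Choose $\Psi\in C_c^\infty(\mathbb R^2;\mathbb R^{3\times2})$ with $\int\nabla_{y'}Y_\infty:\Psi\,dy'=1$, and set

$$\chi(t,z)=\int_{\mathbb R^2}\nabla_{y'}(X-\mathrm{id})(t,y',z):\Psi(y')\,dy'.$$

Then $\chi(0,z)\to0$ as $z\to-\infty$, and $\chi(0,z)\to1$ as $z\to+\infty$. Moreover,

$$\partial_t\chi=\int\nabla_{y'}v:\Psi\,dy',\qquad\partial_z\chi=-\int h\cdot\operatorname{div}_{y'}\Psi\,dy'.$$

Using (3.3) and (5.2), we obtain, for $p=2,\infty$,

$$\|\chi(t)-\chi(0)\|_{L^2(\mathbb R)}\lesssim r^{1/2},\qquad\|\partial_z\chi\|_{L^p(\mathbb R)}\lesssim\|h\|_{L^p},\qquad|\partial_t\chi|\lesssim\|\nabla u\|_{L^\infty}.\tag{7.1}$$

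Let $L\ge1$. By the first bound in (7.1), there are points $z_+\in[Lr,2Lr]$ and $z_-\in[-2Lr,-Lr]$ with

$$|\chi(t,z_\pm)-\chi(0,z_\pm)|\lesssim L^{-1/2}.$$

Fix $L$ large, independently of $t$. Then

$$\chi(t,z_+)-\chi(t,z_-)\ge\tfrac12.\tag{7.2}$$

By Hölder's inequality and (7.1), $1\lesssim(4Lr)^{1-1/p}\|h(t)\|_{L^p}$. Since $h=(B/\rho-e_3)\circ X$ and $J\simeq1$, it follows that

$$\|(\rho-1,B-e_3)(t)\|_{L^p}\gtrsim(1+t)^{-\frac12(1-\frac1p)},\qquad p=2,\infty.$$

Finally, define $t_1$ by $1+t_1=L_1^2(1+t)$, where $L_1$ is another large constant. By (5.1), $\|h(t_1)\|_{L^\infty}\lesssim(L_1r)^{-1}$, with $r=(1+t)^{1/2}$. For $L_1$ large, independently of $t$, the same two points therefore satisfy

$$|\chi(t_1,z_+)-\chi(t_1,z_-)|\le CL/L_1\le\tfrac14.$$

Comparing with (7.2) and using the last bound in (7.1), we get

$$\int_t^{t_1}\|\nabla u\|_{L^\infty}\,ds\ge c>0\qquad\text{for every }t\ge0.$$

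Summing over the intervals $L_1^{2j}\le1+s\le L_1^{2j+2}$ gives the logarithmic lower bound. ∎
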